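\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace*{\fill} $\Box$\medskip}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\cE{{\cal E}}
\def\cH{{\cal H}}
\def\cU{{\cal U}}
\def\fa{{\mathfrak a}}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Sharp asymptotics for the level sets of discrete harmonic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bolthausen and M\"unch-Berndl proved that the harmonic measure of a subset of $\{1,\dots,n\}^d$, $d\ge2$, gives mass at least $n^{-\b}$ to at most $n^{\rho}$ points, where $\rho=\rho(d,\b)<d$. We show that the best exponent satisfies
$$
\rho(d,\b)=d-(\kappa_d+o(1))\,\b^{1-d},\qquad \b\to\infty ,
$$
and we identify $\kappa_d$ in terms of the Faber--Krahn constant of $\R^{d-1}$ and the cost of critical branched transport in $\R^d$. In the plane $\kappa_2>1$, so for large $\b$ the exponent lies strictly below Kraetzer's value $2-1/\b$. The estimates are uniform in $n$ and $\b$.
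\end{abstract}

\section{Introduction}

Fix $d\ge2$, and let $\P^x$ be the law of simple random walk $(S_i)_{i\ge0}$ on $\Z^d$ with $S_0=x$. For $A\subset\Z^d$ put $\tau_A=\inf\{i\ge0: S_i\in A\}$ and $\tau_A^+=\inf\{i\ge1: S_i\in A\}$. The harmonic measure of $A$ seen from $x$ has the weights
$$
\nu_{A,x}(y)=\P^x(\tau_A<\infty,\ S_{\tau_A}=y).
$$
With $Q^d(n)=\{1,\dots,n\}^d$, we study
$$
M(n,\b)=\max_{A\subset Q^d(n),\ x\in\Z^d}\big|\{y:\nu_{A,x}(y)\ge n^{-\b}\}\big| .
$$

Its size is governed by a variational problem for trees. Put $\a=1-1/d$. For an integer $N\ge2$, divide $[0,1]^d$ into $N^d$ equal cubes and let $Z_N$ be the set of their centers. An \emph{$N$-tree} is a finite rooted tree whose vertices are placed in $[0,1]^d$, with the root at the center and with $N^d$ leaves, one at each point of $Z_N$. Edges are straight segments. They may cross or have length $0$. An edge $e$ has length $|e|$ and weight $w_e$, the proportion of the leaves which lie below it. Define
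$$
g(N)=\inf_{N\text{-trees}}\ \sum_e w_e^{\a}|e|,\qquad
\Gamma=\Gamma_d=\inf_{N\ge2}\frac{g(N)}{\log N}.
$$
Let $\omega_k$ be the volume of the unit ball in $\R^k$, and let $j^2$ (with $j>0$) be the lowest Dirichlet eigenvalue of $-\Delta$ in the unit ball of $\R^{d-1}$. Put
$$
\kappa_d=\omega_{d-1}\,j^{\,d-1}\,\Gamma_d^{\,d}.
$$
Lemma \ref{L:Gamma} below gives $2\a\,\omega_d^{-1/d}<\Gamma_d\le\sqrt d/(2\log2)$. In particular $0<\kappa_d<\infty$, and
$$
1<\kappa_2<3.3,\qquad 10<\kappa_3<36 .
$$
Our result is the following.

\medskip\noindent
{\bf Theorem.} {\it For every $\eta>0$ there are $\b_0$ and $C$, depending only on $d$ and $\eta$, such that for all $\b\ge\b_0$ and all $n\ge2$:

\smallskip
(A)\quad $M(n,\b)\ \le\ C\,n^{\,d-(\kappa_d-\eta)\b^{1-d}}$,

\smallskip
(B)\quad $M(n,\b)\ \ge\ C^{-1}n^{\,d-(\kappa_d+\eta)\b^{1-d}}$.

\smallskip\noindent
Hence $\rho(d,\b)=\limsup_{n\to\infty}\log M(n,\b)/\log n$ satisfies
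$$
\lim_{\b\to\infty}\b^{d-1}\big(d-\rho(d,\b)\big)=\kappa_d .
$$}

\noindent
{\bf Remarks.} (1) Bolthausen and M\"unch-Berndl \cite{BM}, improving on Benjamini \cite{Ben} by the method of Bourgain \cite{Bou}, proved that $\rho(d,\b)<d$ and that $\rho(d,\b)\to d$. Following the constants through their proofs gives
$$
c\,\b^{-d}(\log\b)^{-d-1}\le d-\rho(d,\b)\le C\b^{-1}
$$
for large $\b$. We know of no later improvement. The theorem determines both the order and the leading constant. We do not have a closed form for $\Gamma_d$.

(2) Since $\b$ may depend on $n$, the theorem also covers thresholds smaller than any power of $n$. If $t/\log n\to\infty$ and $t=o((\log n)^{d/(d-1)})$, the largest possible number of points of harmonic measure at least $e^{-t}$ is
$$
n^d\exp\big(-(\kappa_d+o(1))\,(\log n)^d/t^{d-1}\big).
$$
Such points can fill a positive proportion of $Q^d(n)$ if and only if $t$ is at least of order $(\log n)^{d/(d-1)}$.

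(3) The closest results in the continuum are planar. Jones and Makarov \cite{JM} found the order $1/\b$ for the corresponding dimension deficit. Binder, Ivrii, Prause and Smirnov \cite{BIPS}, building on OpenAI's proof of Brennan's conjecture, recently showed that the integral means spectrum of bounded univalent functions is at most Kraetzer's $t^2/4$ on $[-2,2]$. They also state strict inequality for $0<|t|<2$. The dimension bound dual to $t^2/4$ is $2-1/\b$. On the lattice, our theorem replaces the coefficient $1$ of $1/\b$ by the optimal one, and this is strictly larger. In higher dimensions, the power $d-1$ appears in the work of Koskela and Rohde \cite{KR} on domains with a quasihyperbolic growth condition. The recent bounds on the dimension of harmonic measure in \cite{BJ,CS} concern points which are typical for the measure, and not the regime $\b\to\infty$. We prove nothing here about continuous harmonic measure.

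(4) The cost $\sum w_e^\a|e|$ is due to Gilbert \cite{Gil}; see \cite{BCM} for the theory of branched transport. The exponent $1-1/d$ is the critical one, and a logarithmic lower bound at this exponent was proved by Bethuel \cite{Bet}. Oudet and Santambrogio \cite{OS} obtained such costs as limits of elliptic energies concentrated on thin tubes. The examples for (B) refine the corridor constructions of \cite{JM,BM}. For (A) we use Carleman's idea of estimating harmonic measure through eigenvalues of cross sections, in the form of Agmon's weighted estimates \cite{Ag}. Our coarse graining is in the spirit of Sznitman's enlargement of obstacles \cite{Sz}, and entropy is used much as in Shmerkin's treatment of porous measures \cite{Sh}.

\section{Proof}

We write $\|\cdot\|$ for the Euclidean norm and $B(x,r)$ for a closed ball. For a set $B$, $|B|$ is its cardinality if $B\subset\Z^d$ and its volume otherwise. $\cH^k$ is Hausdorff measure. Constants $c,C$ may change from line to line, and depend only on $d$ unless we say otherwise.

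\subsection{Proof of Theorem (B)}

We remove from the cube a hierarchy of thin tubes which follow an almost optimal tree. Fix a small $\eta>0$ and an $N$-tree of cost $g\le(\Gamma+\eta)\log N$. Projecting its vertices, we may assume that it lies in the convex hull of $Z_N$. In this subsection constants may depend on $\eta$ and on the tree.

The \emph{tube} of radius $r$ around a segment $[p,q]$ is the open round cylinder of radius $r$ whose axis is $[p,q]$, prolonged by $r$ at both ends. If $p=q$, the direction of the axis is arbitrary.

\begin{Lemma}\label{L:tube}
There is $r_0$ such that for $r\ge r_0$, the walk started in $B(p,r/2)$ reaches $B(q,r/2)$ without leaving the tube with probability at least $c\exp(-(1+\eta)j\|p-q\|/r)$.
\end{Lemma}

\noindent{\bf Proof.} Consider first standard Brownian motion, with $r=1$ and $\|p-q\|=T$ large, and run it for time $t=T/j$. The transversal component stays in the unit ball and ends within $1/8$ of the axis with probability at least $ce^{-j^2t/2}$. The independent longitudinal component ends within $1/8$ of $T$ with probability at least $ct^{-1/2}e^{-(T+1)^2/2t}$. Given its endpoint, it leaves $(-1,T+1)$ with probability at most $2e^{-j}<1/2$, by reflection. So the probability in question is at least $cT^{-1/2}e^{-jT}$.

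Fix $T$ so that this exceeds $2e^{-(1+\eta)jT}$. By the invariance principle, for $r\ge r_0$ the walk passes a piece of length $Tr$ with probability at least $e^{-(1+\eta)jT}$, and a shorter piece with probability at least $c$. By compactness, this is uniform in the direction and the starting point. Now use the strong Markov property.\qed

Increase $r_0$ so that $r_0\ge\sqrt d/\eta$, and put
$$
\d=(1+\eta)^3j(\Gamma+\eta)/\b,\qquad \ell_i=(n-1)N^{-i}.
$$
As $M(n,\b)\ge1$, we may assume that $n$ exceeds a large constant. Call a lattice point even if all its coordinates are even. Since $d\ge2$, any lattice point $z$ is joined to any even point $y$ by a path of at most $C(\|z-y\|+1)$ steps which meets no even point in between.

If $\d\ell_1<r_0$, let $A$ consist of all even points of $Q^d(n)$ and let $x=(1,\dots,1)$. Then $\nu_{A,x}\ge e^{-C/\d}\ge n^{-\b}$ on $A$, and (B) follows.

Otherwise let $m\ge1$ be maximal with $\d\ell_m\ge r_0$. For $0\le i<m$, place a scaled copy of the tree in each of the $N$-adic subcubes of $[1,n]^d$ of side $\ell_i$. Surround the copy of the edge $e$ by a tube of radius $\d\ell_iw_e^{1/d}\ge r_0$, and call these the tubes of level $i$. Let $A$ be the set of even points of $Q^d(n)$ which lie in no tube, and let $x$ be a lattice point nearest to the center of $[1,n]^d$.

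Let $Y$ be uniform in $[1,n]^d$. Its $N$-adic digits $\zeta_1,\zeta_2,\dots$ are independent and uniform in $Z_N$. Let $J$ be the least integer with $\sqrt d\,N^{-J}\le\eta\d/N$. Let $F_i$ be the event that the $N$-adic cube of side $\ell_{i+J}$ containing $Y$ is within distance $\sqrt d$ of a tube of level $i$. For small $\d$, this event depends only on $\zeta_{i+1},\dots,\zeta_{i+J}$, and
$$
\P(F_i)\le\sum_e\omega_{d-1}\big((1+2\eta)\d w_e^{1/d}\big)^{d-1}(|e|+C\d)
\le p:=(1+3\eta)^{d-1}\omega_{d-1}\d^{d-1}g .
$$
The Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} says the following. If each of $m$ events has probability at most $q(1-q)^{2J}$, and is independent of the family of all but $2J$ of the others, then none occurs with probability at least $(1-q)^m$. Since $pJ\to0$ as $\d\to0$, we may apply it with $q=(1+\eta)p$.

For $\zeta\in Z_N$ let $V(\zeta)=\sum w_e^{-1/d}|e|$, summed over the path from the root to $\zeta$. The mean of $V$ is $g$. By Hoeffding's inequality,
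\begin{equation}\label{V}
V(\zeta_1)+\dots+V(\zeta_m)\le(1+\eta)gm
\end{equation}
fails with probability at most $e^{-cm}$, where $c$ does not depend on $\d$. So for small $\d$, with probability at least $c(1-q)^m$, (\ref{V}) holds and no $F_i$ occurs.

Take such a $Y$, and an even point $y\in Q^d(n)$ with $\|y-Y\|_\infty\le1$. Then $y\in A$. Let the walk from $x$ follow the tubes prescribed by $\zeta_1,\dots,\zeta_m$. Successive radii decrease by a factor of at most $N$, so each change of tube succeeds with probability at least $c$. At the end the walk is within $C\ell_m\le C/\d$ of $y$, and can reach $y$ along a fixed path as above. By Lemma \ref{L:tube} and $m\log N\le\log n$,
$$
\log\frac1{\nu_{A,x}(y)}\le\frac{(1+\eta)^2jgm}{\d}+Cm+\frac C\d\le\b\log n
$$
if $\d$ is small and $n$ is large. The number of these points $y$ is at least $cn^d(1-q)^m$. Finally,
$$
m\log\frac1{1-q}\le(1+O(\eta))\,\omega_{d-1}\d^{d-1}(\Gamma+\eta)\log n
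=(\kappa_d+O(\eta))\,\b^{1-d}\log n ,
$$
where the constants in $O(\eta)$ depend only on $d$. This proves (B).\qed

\subsection{The cost of trees}

\begin{Lemma}\label{L:Gamma}
With $\Gamma_*=2\a\,\omega_d^{-1/d}$ we have $\Gamma_*<\Gamma\le\sqrt d/(2\log2)$.
\end{Lemma}

\noindent{\bf Proof.} Joining the root directly to $Z_2$ gives $g(2)\le\sqrt d/2$. Attaching scaled copies of a tree to its leaves gives $g(N^k)\le k\,g(N)$. It therefore suffices to show that $g(N)\ge(\Gamma_*+c)\log N-C$.

Take an $N$-tree of cost $g$. Inserting edges of length $0$, we may assume that the root has one child and that every vertex has at most two. Let $B_e$ be the union of the cubes whose centers are the leaves below $e$, so $|B_e|=w_e$. For a point $p$ on an edge with unit direction $\xi$, pointing away from the root, put $k_p(y)=\xi\cdot(y-p)/\|y-p\|^2$. This is the derivative of $\log\|y-p\|$ as $p$ moves towards the root $o$. If $z(y)\in Z_N$ is the center of the cube containing $y$, then by scaling
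\begin{equation}\label{logid}
\sum_e\int_e\int_{B_e}k_p(y)\,dy\,dp=\int_{[0,1]^d}\log\frac{\|y-o\|}{\|y-z(y)\|}\,dy=\log N .
\end{equation}
The sets $\{k_p>s\}$, $s>0$, are balls with $p$ on their boundary. Let $D_p$ be the one of volume $w_e$, with level $s$ and radius $R$. Its center is $p+R\xi$. Polar coordinates give $\int_{D_p}k_p=w_e/(2\a R)=w_e^\a/\Gamma_*$, and so
\begin{equation}\label{bath}
\int_{B_e}k_p=\frac{w_e^\a}{\Gamma_*}-\int_{B_e\triangle D_p}|k_p-s| .
\end{equation}
In particular $g\ge\Gamma_*\log N$.

Let $\e>0$ be small. Call $p$ \emph{round} if $|B_e\triangle D_p|\le\e w_e$. Write $g=g_1+g_2$, where $g_1$ is the cost of the round points. If $w_e=1$, the volume of $\{|k_p-s|<t\}$ tends to $0$ with $t$. By scaling, the last integral in (\ref{bath}) is thus at least $c(\e)w_e^\a$ when $p$ is not round. With (\ref{logid}),
\begin{equation}\label{gain}
g\ge\Gamma_*\log N+c(\e)\,g_2,\qquad c(\e)>0 .
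\end{equation}

It remains to bound $g_2$ from below. At each branch point, call one child edge of smallest weight \emph{light}. The tree splits into descending paths, each of which starts with the root edge or a light edge and contains no further light edge. Cut these paths into pieces, starting a new piece whenever the weight falls below $(1-\e)w_\sigma$. Here $w_\sigma$ is the first weight of the current piece $\sigma$.

If $e'$ denotes the parent of the edge $e$, then $\sum_ew_e\log(w_{e'}/w_e)=d\log N$. If $\sigma$ does not end at a leaf, the light children of its edges have total weight at least $\e w_\sigma$. They contribute at least $c\,w_\sigma\e\log(1/\e)$ to this sum. Indeed, either one of them has weight at least $\e w_\sigma$ and suffices by itself, or each has $w_{e'}/w_e\ge(1-\e)/\e$. The pieces ending at leaves have total weight at most $2$. Hence
\begin{equation}\label{pieces}
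\sum_\sigma w_\sigma\le2+\frac{C\log N}{\e\log(1/\e)} .
\end{equation}

Suppose that $\sigma$ contains a round point $p_0$, and let $D_{p_0}$ have center $x_0$ and radius $R$. For every round $p\in\sigma$ we have $|D_p\triangle D_{p_0}|\le3\e w_\sigma$, so the center and radius of $D_p$ are within $C\e R$ of $x_0$ and $R$. Thus at round points $\big|\|p-x_0\|-R\big|\le C\e R$, and $\|p-x_0\|$ grows at rate at least $1/2$ towards the root. Truncate $\|p-x_0\|$ at $R\pm2C\e R$ and integrate its derivative along $\sigma$. We find that half the length of the round part of $\sigma$ exceeds the length of the remaining part by at most $4C\e R$. Multiplying by $w_\sigma^\a$ and using (\ref{pieces}),
$$
g_1\le3g_2+C+C\log N/\log(1/\e).
$$
Since $g_1+g_2\ge\Gamma_*\log N$, a small fixed $\e$ gives $g_2\ge\frac18\Gamma_*\log N-C$. Insert this in (\ref{gain}).\qed

In the proof of (A) we shall meet families of continua in place of trees. A continuum is a nonempty compact connected set. If its $\cH^1$-measure is finite, it is rectifiable and arcwise connected \cite[Chapter 3]{Fal}.

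\begin{Lemma}\label{L:cont}
Let $N$ be a power of $2$. For $z\in Z_N$ let $\g_z\subset[0,1]^d$ be a continuum with $\cH^1(\g_z)<\infty$, at distance at most $d/N$ both from $z$ and from the boundary of $[0,1]^d$. Put $w=N^{-d}\sum_z1_{\g_z}$. Then
$$
\int w^\a\,d\cH^1\ge\Gamma\log N-C_1,\qquad C_1=C_1(d).
$$
\end{Lemma}

\noindent{\bf Proof.} Enlarge each $\g_z$ as follows. Join it to $z$, and to the center of a dyadic $(d-1)$-cube of side $1/N$ in a face of $[0,1]^d$, by segments of length at most $C/N$. Continue through the centers of the dyadic ancestors in that face, and then to the center $o$ of $[0,1]^d$. As $t^\a$ is subadditive, the first two kinds of segments add at most $CN^dN^{-d\a}N^{-1}=C$ to the integral. Generation $i$ in the faces consists of at most $C2^{i(d-1)}$ segments of length at most $C2^{-i}$ and total weight $1$. By H\"older's inequality it adds at most $C2^{-i/d}$. So, at a bounded cost, we may assume that $\g_z$ contains $z$ and $o$.

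On $\Sigma=\bigcup\g_z$ the function $w^{-1/d}$ is lower semicontinuous, with values in $[1,N]$. Hence each $z$ is joined to $o$ by an arc in $\Sigma$ which minimizes $\int w^{-1/d}d\cH^1$. Choose these arcs one after another, and let each follow an earlier arc from the first point where it meets one. They remain minimizing and form a finite tree. Its weight function $w'$ satisfies $\int w'w^{-1/d}\le\int w^\a$. By concavity, as in \cite{San},
$$
\int (w')^\a\,d\cH^1\le\int_\Sigma\big(w^\a+\a w^{-1/d}(w'-w)\big)\,d\cH^1\le\int w^\a\,d\cH^1 .
$$
Straightening the edges gives an $N$-tree, so the left side is at least $g(N)\ge\Gamma\log N$.\qed

\subsection{Solid cubes and holes}\label{S:holes}

From now on $Q_0\subset\Z^d$ is a cube of side $2^K$, and $A\subset Q_0$ is nonempty. The word cube means a dyadic subcube of $Q_0$, and $\ell(Q)=|Q|^{1/d}$. Let $\mu$ be the uniform distribution on $A$, let $\mu_Q=\mu(\,\cdot\,|Q)$, and put
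$$
H=\log(|Q_0|/|A|).
$$
We aim at a lower bound for $H$. Terms with a factor $\mu(Q)=0$ are omitted from all sums.

Let $\cE(f)=\sum(f(x)-f(y))^2$, summed over the edges of $\Z^d$, and let $\cE_Q(f)$ be the sum over the edges inside $Q$. If $f_Q$ is the mean of $f$ over $Q$, Poincar\'e's inequality reads $\sum_Q(f-f_Q)^2\le C\ell(Q)^2\cE_Q(f)$.

Call $P\subset Q$ \emph{heavy for $Q$} if $\mu_Q(P)>(\ell(P)/\ell(Q))^{d-1}$. Call $Q$ \emph{solid} if it meets $A$ and at least half of the points of $A\cap Q$ lie in no cube heavy for $Q$.

\begin{Lemma}\label{L:solid}
(i) If $Q$ is solid and $f=0$ on $A$, then $\sum_Qf^2\le C\ell(Q)^2\cE_Q(f)$.

(ii) $\sum_{Q\text{ not solid}}\mu(Q)\le CH$.
\end{Lemma}

\noindent{\bf Proof.} (i) Let $\sigma$ be the uniform distribution on the points of $A\cap Q$ which lie in no heavy cube. Then $\sigma(P)\le2(\ell(P)/\ell(Q))^{d-1}$ for all $P\subset Q$. For a child $P'$ of $P$, Poincar\'e's inequality gives $|f_{P'}-f_P|\le C\ell(P)^{1-d/2}\cE_P(f)^{1/2}$. Telescope from $Q$ down to a point, integrate with respect to $\sigma$, and use Cauchy--Schwarz in each generation:
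$$
|f_Q|\le C\sum_{P\subset Q}\sigma(P)\ell(P)^{1-d/2}\cE_P(f)^{1/2}
\le C\ell(Q)^{1-d/2}\cE_Q(f)^{1/2}\sum_{i\ge0}2^{-i/2}.
$$
Another application of Poincar\'e's inequality gives (i).

(ii) For $y\in A$ let $Q_i(y)$ be the cube of side $2^{K-i}$ containing $y$, and put $t_i(y)=2^d\mu(Q_{i+1}(y))/\mu(Q_i(y))$. Then $\sum_i\log t_i(y)=H$. If $y$ lies in a cube heavy for $Q_i(y)$, then $t_i\cdots t_{i'-1}>2^{i'-i}$ for some $i'>i$, and hence $\sum_{i\le l<i'}(\log_2^+t_l)^2\ge i'-i$. Going from left to right, we cover the set of these $i$ by disjoint intervals $[i,i')$ of this kind. Therefore
$$
\sum_{Q\text{ not solid}}\mu(Q)\le2\sum_i\int(\log_2^+t_i)^2\,d\mu .
$$
For $0\le t\le2^d$ we have $t(\log_2^+t)^2\le C(t\log t-t+1)$. The numbers $2^d\mu_Q(Q')$, for the children $Q'$ of a cube $Q$, have arithmetic mean $1$. So $\int(\log_2^+t_i)^2d\mu\le C\int\log t_i\,d\mu$, and (ii) follows.\qed

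Let $\d>0$ be a small parameter and $L=\lceil\d^{-1/4}\rceil$. The symbol $o(1)$ refers to $\d\to0$ and is uniform in $A$ and $K$. By Lemma \ref{L:solid}(ii) there is an integer $i_0\in[L,2L)$ such that the non-solid cubes of sides $2^{i_0+iL}$, $i\ge0$, satisfy $\sum\mu(Q)\le CH/L$.

A \emph{block} is a cube $R$ of side $2^{i_0+iL}$ with $i\ge1$. Its \emph{cells} are its subcubes of side $2^{-L}\ell(R)\ge2^L$. Let $U_R$ be the union of its non-solid cells, and put
$$
h(R)=\frac{|U_R|}{|R|},\qquad
H(R)=\sum_{P\text{ cell of }R}\mu_R(P)\log\frac{\mu_R(P)}{|P|/|R|}.
$$
The entropy inequality, applied to the function $-\sqrt L\,1_{U_R}$, gives
$$
H(R)\ge-\sqrt L\,\mu_R(U_R)+(1-e^{-\sqrt L})\,h(R).
$$
By the chain rule for relative entropy and the choice of $i_0$,
\begin{equation}\label{entropy}
\sum_R\mu(R)H(R)\le H,\qquad \sum_R\mu(R)h(R)\le(1+o(1))H .
\end{equation}

The \emph{holes} of $R$ are the maximal cubes $B\subset R$ with $|U_R\cap B|>|B|/2$. They are unions of cells, and they cover $U_R$. For $z\in U_R$ let $b(z)$ be the side of the hole containing $z$, and put $b(z)=0$ on $R\setminus U_R$. If $f=0$ on $A$ and $2^{-L}\ell(R)\le b\le\ell(R)$, then
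\begin{equation}\label{poinc}
\sum_{z\in R:\ b(z)<b}f(z)^2\le Cb^2\,\cE(f).
\end{equation}
To see this, round $b$ up to a power of $2$ and let $B\subset R$ be a cube of side $b$. Lemma \ref{L:solid}(i) gives $\sum_{B\setminus U_R}f^2\le Cb^2\cE_B(f)$. If $B$ contains a point $z\in U_R$ with $b(z)<b$, then $|B\setminus U_R|\ge|B|/2$, and Poincar\'e's inequality extends the bound to all of $B$. Now sum over $B$.

\subsection{Estimate of the crossing probability}

Fix $0<\eta<1/2$ and $N=2^k\ge4$. Put $\theta=\theta_0/N$, where $\theta_0=\theta_0(d,\eta)\in(0,1)$ is chosen in the proof of Lemma \ref{L:cross}.

A \emph{window} of a block $R$ is a cube $Q\subset R$ whose side $\ell$ is at least $\d^{-2}$ times the side of a cell. It is \emph{regular} if $|U_R\cap Q'|\le\d^{1/2}|Q'|$ for all cubes $Q'$ with $Q\subset Q'\subset R$. A hole which meets a regular window lies inside it and has side $o(\ell)$.

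Let $\pi$ be the homothety which takes $Q+[-\frac12,\frac12]^d$ to $[0,1]^d$. We record the holes in $Q$ by the measure
$$
m_Q(G)=\frac{\d^{1-d}}{|Q|}\sum_{z\in U_R\cap Q,\ \pi z\in G}\varphi\Big(\frac{b(z)}{\d\ell}\Big),\qquad
\varphi(t)=\begin{cases}0,&t<\theta,\\ 1,&\theta\le t\le1,\\ 4d^2t^{1-d},&t>1.\end{cases}
$$
Its total mass is denoted by $|m_Q|$. Put $\fa=j\,\omega_{d-1}^{1/(d-1)}$, so that $\kappa_d=\fa^{d-1}\Gamma^d$. Probabilities will be measured on the scale
$$
\Lambda(p)=\a(1+\eta)\,\frac\d\fa\,\log\frac1p .
$$

Let $G\subset(0,1)^d$ be compact, $\xi$ a unit vector and $h>0$. A \emph{$(G,\xi,h)$-crossing} is a piece $S_s,\dots,S_{s'}$ of the walk, with $s'<\tau_{Q^c}$, which lies in $\pi^{-1}G\setminus A$ and satisfies $|(S_{s'}-S_s)\cdot\xi|\ge h\ell$. Let $p(G,\xi,h)$ be the probability that such a crossing occurs, maximized over the starting point.

\begin{Lemma}\label{L:cross}
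Consider a sequence of regular windows, each with its own $A$, $K$ and $\d$, such that $\d\to0$ and $m_Q$ converges weakly to a finite measure $m$. Then for all $G,\xi,h$ and all $v\in[N^{-d},1]$,
\begin{equation}\label{cross}
\liminf\Lambda\big(p(G,\xi,h)\big)\ge v^{-1/d}h-\frac{m(G)}{d\,v}.
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} Let $D=\Z^d\cap\pi^{-1}G$. Let $Y$ be the union of the unit cubes centered at the points $z\in D$ with $b(z)\ge\theta\d\ell$, and let $Y^+=Y+[-d,d]\,\xi$. With $\Pi_t=\{x\in\R^d:x\cdot\xi=t\}$, put
$$
r(t)=\fa\min\Big\{\cH^{d-1}(Y^+\cap\Pi_t)^{-1/(d-1)},\ \frac{2N}{\d\ell}\Big\}.
$$
Define $r^*(t)$ in the same way with $Y$ in place of $Y^+$, and write $r^*(x)=r^*(x\cdot\xi)$. Then $r(t)\le r^*(t')$ whenever $|t-t'|\le d$. Note that $\d\ell\to\infty$.

\emph{Step 1: a Hardy inequality.} The Faber--Krahn inequality states that a compactly supported Lipschitz function $F$ on $\R^{d-1}$ satisfies
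$$
\fa\|F\|_2\le|\{F\ne0\}|^{1/(d-1)}\|\nabla F\|_2 .
$$
Let $X\subset\R^{d-1}$ have finite positive measure, and put $s=2\|F1_{X^c}\|_2/\sqrt{\eta|X|}$. By Chebyshev's inequality, $|\{|F|>s\}|\le(1+\eta/4)|X|$. Applying Faber--Krahn to $(|F|-s)_+$, we get
\begin{equation}\label{FK}
\|F\|_2\le(1+\eta/4)\,\fa^{-1}|X|^{1/(d-1)}\|\nabla F\|_2+(1+2\eta^{-1/2})\|F1_{X^c}\|_2 .
\end{equation}
This is trivially true also for $|X|=0$.

Let $f:\Z^d\to\R$ be supported in $D\setminus A$. Let $\tilde f$ be its multilinear interpolation, and $\bar f$ its extension which is constant on the unit cubes centered at lattice points. Then $\|\nabla\tilde f\|_2^2\le\cE(f)$ by Jensen's inequality, and $\|\tilde f-\bar f\|_2^2\le C\cE(f)$. So (\ref{poinc}) gives $\|\tilde f1_{Y^c}\|_2\le C\theta\d\ell\,\cE(f)^{1/2}$. Apply (\ref{FK}) to $\tilde f$ on $\Pi_t$ with $X=Y\cap\Pi_t$, multiply by $r^*(t)$, and take the $L^2$-norm in $t$. The result is
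$$
\|r^*\tilde f\|_2\le\big(1+\eta/4+C\eta^{-1/2}\theta_0\big)\cE(f)^{1/2}.
$$
Choose $\theta_0$ so that $C\eta^{-1/2}\theta_0\le\eta/8$. As $\sup r^*\to0$, we obtain for small $\d$
\begin{equation}\label{hardy}
\|r^*\bar f\|_2\le(1+\eta/2)\,\cE(f)^{1/2}.
\end{equation}

\emph{Step 2: a single attempt.} In the rest of this proof, constants may depend on $\eta$ and $N$. Fix $z\in D$, and let $I=[t_0,t_1]$ with $t_0=z\cdot\xi+\d\ell$ and $t_1=t_0+(h-5\d)\ell$. Let $u(x)$ be the probability that the walk from $x$ reaches the half-space $\{y\cdot\xi\ge t_1+\d\ell\}$ while staying in $D\setminus A$. Outside this half-space $u$ is subharmonic, and it is harmonic there wherever it does not vanish. Put
$$
\chi(t)=\exp\Big(\frac1{1+\eta}\int_{I\cap[t,\infty)}r\Big)\qquad\text{for }t\le t_1 .
$$
Let $\chi$ decrease linearly from $1$ to $0$ on $[t_1,t_1+\d\ell]$ and vanish beyond. Write $\chi_x=\chi(x\cdot\xi)$ and $f=\chi u$. Since $u$ is harmonic on the support of $\chi^2u$, summation by parts gives
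$$
\cE(f)=\sum_{\text{edges }xy}u(x)u(y)(\chi_x-\chi_y)^2
\le\frac12\sum_xu(x)^2\sum_{y\sim x}(\chi_x-\chi_y)^2 .
$$
We have $\frac12\sum_{y\sim x}((y-x)\cdot\xi)^2=1$. Also, if $|t-x\cdot\xi|\le1$, then $r(t)\le r^*$ on the unit cube centered at $x$. So the points with $x\cdot\xi\le t_1-1$ contribute at most $(1+o(1))(1+\eta)^{-2}\|r^*\bar f\|_2^2$. The other points contribute at most $C\ell^d(\d\ell)^{-2}$. By (\ref{hardy}), the first contribution can be absorbed on the left. Since $f$ is supported in $Q$, it follows that
$$
\sum f^2\le C\ell^2\cE(f)\le C\d^{-2}\ell^d .
$$
A nonnegative subharmonic function satisfies $u(z)^2\le Cs^{-d}\sum_{B(z,s)}u^2$, by the bound on the exit distribution of a ball in \cite[Lemma 1.7.4]{Law}. On $B(z,\d\ell)$ we have $\chi=\chi(t_0)$. Thus
\begin{equation}\label{attempt}
u(z)\le C\d^{-1-d/2}\exp\Big(-\frac1{1+\eta}\int_Ir\Big).
\end{equation}

\emph{Step 3: the exponent.} Put $a(t)=(\d\ell)^{1-d}\cH^{d-1}(Y^+\cap\Pi_t)$. The inequality between weighted arithmetic and geometric means gives $\a a^{-1/(d-1)}+a/(dv)\ge v^{-1/d}$. Moreover $2\a N\ge v^{-1/d}$. Hence
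\begin{equation}\label{amgm}
\a\frac{\d\ell}\fa\,r(t)\ge v^{-1/d}-\frac{a(t)}{d\,v}.
\end{equation}
Consider the holes $B$ which meet $D$, and call $B$ large if $\ell(B)>\d\ell$. Let $m'$ be the $m_Q$-mass of the large ones and $m''$ that of the others. All these holes have side $o(\ell)$ and $G$ is compact, so $m'+m''\le m(G)+o(1)$.

Let $I'$ be the set of $t$ for which $\Pi_t$ meets the part of $Y^+$ coming from large holes. A large hole $B$ has mass at least $2d^2\ell(B)/\ell$, and contributes at most $2d\,\ell(B)$ to $|I'|$. So $|I'|/\ell\le m'/d$. Since the sides of the cells tend to infinity, thickening a cell by $d$ multiplies its volume by $1+o(1)$. So $\ell^{-1}\int_{I\setminus I'}a\le(1+o(1))m''$. Integrating (\ref{amgm}) over $I\setminus I'$ and using $v^{-1/d}\le v^{-1}$, we get, uniformly in $z$,
\begin{equation}\label{exponent}
\a\frac\d\fa\int_Ir\ge v^{-1/d}h-\frac{m(G)}{d\,v}-o(1).
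\end{equation}

\emph{Step 4: all attempts.} Let $T_0=0$, and let $T_{i+1}$ be the first time after $T_i$ at which the walk is at distance at least $\d\ell$ from $S_{T_i}$. The martingale $(S_{T_i})$ has orthogonal increments, so the expected number of $i$ with $T_i<\tau_{Q^c}$ is at most $C\d^{-2}$. Suppose that a crossing begins at time $s$. Up to the first $T_i\ge s$ the walk moves by at most $3\d\ell$. From $S_{T_i}$ it then advances by at least $(h-3\d)\ell$ in direction $\xi$ or $-\xi$, inside $D\setminus A$. Now (\ref{cross}) follows from (\ref{attempt}) and (\ref{exponent}) for $\pm\xi$, because $\d\log(1/\d)\to0$.\qed

Call the right side of (\ref{cross}), with any admissible choice of $v$, the \emph{value} of the crossing. Stopping the walk each time it completes a crossing, we see that the probability of performing a given finite list of crossings one after another is at most the product of the corresponding $p(G,\xi,h)$. A union bound then gives, in the situation of Lemma \ref{L:cross}:

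\begin{itemize}
\item[$(*)$] Suppose that on the events $E_\d$ the walk performs one of finitely many fixed lists of crossings, and that the values in each list add up to at least $V$. Then $\liminf\Lambda(\P(E_\d))\ge V$.
\end{itemize}

\subsection{An inequality for the regular windows}

Either a window has many holes, or it is hard to escape from it. To state this precisely, let $P$ be one of the $N^d$ subcubes of side $\ell/N$ of a window $Q$, and put
$$
c(Q,P)=\Lambda\Big(\max_{\mathrm{dist}(z,P)\le1}\P^z(\tau_{Q^c}<\tau_A)\Big),\qquad
c(Q)=N^{-d}\sum_Pc(Q,P).
$$

\begin{Lemma}\label{L:window}
There is $\d_0=\d_0(d,\eta,N)>0$ such that for $\d<\d_0$ every regular window satisfies
$$
c(Q)+\frac{|m_Q|}d\ge\Gamma\log N-C_1-1 .
$$
\end{Lemma}

\noindent{\bf Proof.} Otherwise there is a sequence of counterexamples with $\d\to0$. We index the subcubes $P$ by their position in $Q$. Passing to a subsequence, we may assume that $m_Q\to m$ weakly, that $c(Q,P)\to c_P<\infty$, and that the images under $\pi$ of the maximizing starting points converge to points $x_P$. Then
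\begin{equation}\label{contra}
N^{-d}\sum_Pc_P+\frac{|m|}d\le\Gamma\log N-C_1-1 .
\end{equation}

\emph{Step 1: escape routes.} Fix $P$, start the walk at the maximizing point, and let $E=\{\tau_{Q^c}<\tau_A\}$. Stop $\pi S$ when it is first outside $(1/N,1-1/N)^d$, and interpolate linearly. Let $X$ be the pair formed by the range and the endpoint of this path. It takes values in the space of pairs (continuum, point) in $[-1,2]^d$, which is compact in the Hausdorff metric. There is a pair $(\g_P,x_P')$ such that
\begin{equation}\label{route}
\liminf\Lambda\big(\P(E,\ X\in\cU)\big)\le c_P\quad\text{for every neighborhood $\cU$ of }(\g_P,x_P').
\end{equation}
If there were none, a finite covering would give $\liminf\Lambda(\P(E))>c_P$. The continuum $\g_P$ contains $x_P$, and a point within $1/N$ of the boundary of $[0,1]^d$. It is either a single point or a subset of $[1/N,1-1/N]^d$.

\emph{Step 2: $\g_P$ has finite length.} Suppose that $\g_P$ is not a point. Let $r$ be small, and take $q$ disjoint closed balls of radius $r$ centered on $\g_P$. A path whose range is close enough to $\g_P$ comes within $r/4$ of each center, and also has points outside each ball. So on $E$ it performs, in each ball, a crossing in a coordinate direction with $h=r/(2\sqrt d)$. By $(*)$ with $v=1$ and (\ref{route}),
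$$
\frac{qr}{2\sqrt d}\le c_P+\frac{|m|}d .
$$
Taking maximal families of balls and letting $r\to0$, we obtain $\cH^1(\g_P)<\infty$.

\emph{Step 3: the cost of a route.} Put $w=N^{-d}\sum_P1_{\g_P}$ and $\Sigma=\bigcup_P\g_P$. Let $\vartheta$ be the density of the absolutely continuous part of $m$ with respect to $\cH^1|_\Sigma$, and put $F=w^{-1/d}-\vartheta/(d\,w)$ on $\Sigma$. We claim that
\begin{equation}\label{routecost}
c_P\ge\int_{\g_P}F\,d\cH^1 .
\end{equation}

Write $\g=\g_P$. We may assume that $\g$ is not a point. Since $\g$ is rectifiable, at $\cH^1$-almost every $x\in\g$ the blow-ups of $\cH^1|_\g$ converge weakly to length measure on a line, with direction $\xi$ say \cite[Theorem 2.83]{AFP}. Let $G^\pm=\{y\in B(x,r):\pm(y-x)\cdot\xi\ge0\}$, and fix a small $\e>0$. For almost every $x\in\g$ and all small $r$, the ball $B(x,r)$ lies in $(0,1)^d$, misses $x_P$ and $x_P'$, and has these properties:
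\begin{itemize}
\item[(i)] $m(G^\pm)\le(\vartheta(x)+\e)r$;
\item[(ii)] $\int_{\g\cap B(x,r)}F\,d\cH^1\le(2F(x)+\e)r$ and $\cH^1(\g\cap B(x,r))\ge r$;
\item[(iii)] $\g\cap B(x,2r)$ lies within $\e r$ of the line $x+\R\xi$.
\end{itemize}
Here (i) and (ii) follow from the weak convergence and the differentiation theorem for Radon measures \cite[Chapter 2]{Mat}. For (iii), note that $\g$ is connected. A point violating (iii) would therefore give length at least $\e r/2$ in $B(x,3r)$ at distance at least $\e r/2$ from the line, contradicting the weak convergence.

By the Vitali covering theorem for Radon measures, finitely many disjoint balls of this kind cover $\g$, up to a set on which $\int|F|\,d\cH^1<\e$. Let $\cU$ and $\d$ be small enough, consider a path in $\{E,\ X\in\cU\}$, and let $B(x,r)$ be one of the balls. The stopped path begins and ends outside this ball and comes within $2\e r$ of $x$. Inside the ball it stays within $2\e r$ of the line. Hence it performs a crossing of type $(G^+,\xi,(1-5\e)r)$ or $(G^-,\xi,(1-5\e)r)$ on its way in, and another on its way out. Take $v=w(x)$. By (i) and (ii), the two values add up to at least
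$$
2F(x)r-C\e r\ \ge\ \int_{\g\cap B(x,r)}(F-C'\e)\,d\cH^1 ,
$$
where $C,C'$ depend only on $d$ and $N$. There are finitely many possibilities for the order of the crossings and for the signs. So $(*)$ and (\ref{route}) give $c_P\ge\int_\g F\,d\cH^1-\e-C'\e\cH^1(\g)$. Letting $\e\to0$ proves (\ref{routecost}).

Finally, average (\ref{routecost}) over $P$ and apply Lemma \ref{L:cont}:
$$
N^{-d}\sum_Pc_P\ge\int_\Sigma\Big(w^\a-\frac\vartheta d\Big)d\cH^1\ge\Gamma\log N-C_1-\frac{|m|}d .
$$
This contradicts (\ref{contra}).\qed

\subsection{Proof of Theorem (A)}

If $\log n\le\b^{d-1}$, then (A) holds with $C=e^{\kappa_d}$, because $M(n,\b)\le n^d$. So let $\log n>\b^{d-1}$, and define $K$ by $2^{K-1}<n\le2^K$. Then $K\ge\b$.

\medskip
{\bf (a) Reduction to escape probabilities.} Let $A'\subset Q^d(n)$ and $x$ attain $M(n,\b)$. We may assume $x\notin A'$, since otherwise $M(n,\b)=1$. The set $Q^d(n)\setminus\{x\}$ is covered by $2d$ lattice cubes of side $2^K$ which do not contain $x$. For one of them, $Q_0$, the set
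$$
A=\{y\in Q_0:\nu_{A',x}(y)\ge n^{-\b}\}
$$
has at least $M(n,\b)/2d$ points. As $A\subset A'$, we have $\nu_{A,x}(y)\ge n^{-\b}$ for $y\in A$.

Let $G_A$ be the Green's function of the walk killed on $A$. By time reversal, $\nu_{A,x}(y)$ is the expected number of visits to $x$ before $\tau_A^+$ of the walk from $y$. This walk must first leave $Q_0$, at a point $z$ say. Bounding effective resistance by graph distance,
$$
G_A(z,x)=G_A(x,z)\le G_A(z,z)\le G_{\{y\}}(z,z)\le2d\,\|z-y\|_1\le C2^K .
$$
Hence, for large $\b$,
\begin{equation}\label{escape}
\P^y(\tau_{Q_0^c}<\tau_A^+)\ge2^{-(\b+2)K}\qquad\text{for all }y\in A .
\end{equation}
We apply the preceding subsections to $Q_0$ and $A$, with
$$
\d=\fa\Gamma/(\b+2).
$$
We shall prove that, for $\b$ large in terms of $d$ and $\eta$,
\begin{equation}\label{goal}
H\ge(1-C\eta)\,\Gamma\d^{d-1}K\log2 .
\end{equation}
Since $\Gamma\d^{d-1}=\kappa_d(\b+2)^{1-d}$ and $|A|\le(2n)^de^{-H}$, this implies (A). We may assume that $H\le\Gamma\d^{d-1}K\log2$, so that $H\le C\d K$.

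\medskip
{\bf (b) Most windows are typical.} Give a window $Q$ of a block $R$ the weight $\lambda(Q)=\mu(R)|Q|/|R|$. The windows of any one size have total weight $1$. Each block has $L-O(\log(1/\d))$ sizes of windows, and $K/L\to\infty$. So the total weight of all windows is $(1-o(1))K$.

Call $Q$ \emph{typical} if $\mu(R)>0$, $Q$ is regular, and $\mu_R(P)\ge(1-\eta)|P|/|R|$ for each of its $N^d$ subcubes $P$. Fix a block $R$ and a size. By the dyadic maximal inequality, the windows which are not regular fill a proportion at most $\d^{-1/2}h(R)$ of $R$. The cubes $P$ are unions of cells. By Pinsker's inequality, those which violate the last condition fill a proportion at most $\eta^{-1}H(R)^{1/2}$. Now use (\ref{entropy}), $\sum_R\mu(R)\le K/L$ and Cauchy--Schwarz. The windows which are not typical have total weight at most
$$
2L\d^{-1/2}H+N^d\eta^{-1}(LKH)^{1/2}=o(K).
$$

\medskip
{\bf (c) Estimate of $\sum\lambda(Q)c(Q)$.} Fix $y\in A$. For each window $Q\ni y$, let $P(y)$ be its subcube of side $\ell(Q)/N$ containing $y$. Split these windows into $k$ classes according to $\log_2\ell(Q)$ modulo $k$. In one class the cubes are nested, $P_1\subset Q_1\subset P_2\subset Q_2\subset\dots$. An escaping walk, after leaving $P_i$, must leave $Q_i$ before hitting $A$. The strong Markov property and (\ref{escape}) give
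$$
\sum_{Q\ni y}c(Q,P(y))\le k\,\Lambda\big(2^{-(\b+2)K}\big)=\a(1+\eta)\,\Gamma K\log N .
$$
For typical $Q$ we have $\lambda(Q)N^{-d}\le\mu(P)/(1-\eta)$. Integrating over $y$ with respect to $\mu$, we obtain
\begin{equation}\label{sumc}
\sum_{Q\text{ typical}}\lambda(Q)c(Q)\le\a\,\frac{1+\eta}{1-\eta}\,\Gamma K\log N .
\end{equation}

\medskip
{\bf (d) Estimate of $\sum\lambda(Q)|m_Q|$.} For every $t>0$,
$$
\sum_{i\in\Z}\varphi(2^it)\le\log_2(1/\theta)+1+8d^2=k+C_2 ,
$$
where $C_2$ depends only on $d$ and $\eta$. Summing first over the windows containing a given point of $U_R$, and then using (\ref{entropy}),
\begin{equation}\label{summ}
\sum_Q\lambda(Q)|m_Q|\le\d^{1-d}(k+C_2)\sum_R\mu(R)h(R)\le(1+o(1))\,\d^{1-d}(k+C_2)H .
\end{equation}

Now sum the inequality of Lemma \ref{L:window} over the typical windows with the weights $\lambda(Q)$. Use (b), (\ref{sumc}) and (\ref{summ}), and divide by $K\log N=Kk\log2$. This gives
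$$
\frac1d\Big(1+\frac{C_2}k\Big)\frac{\d^{1-d}H}{K\log2}\ \ge\ \Gamma\Big(1-\a\,\frac{1+\eta}{1-\eta}\Big)-\frac{C_1+1}{k\log2}-o(1).
$$
Recall that $1-\a=1/d$. Choosing first $k$ large in terms of $d$ and $\eta$, and then $\b$ large, we obtain (\ref{goal}). This proves (A).\qed

\end{document}
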